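\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cell}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\bf The site percolation threshold\\ of decorated random triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
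\maketitle

\begin{abstract}
Percolation thresholds of Boltzmann planar maps are computed by peeling, which requires a spatial Markov property. This property is lost when a map is weighted by the number of its spanning trees, bipolar orientations or Schnyder woods. We prove that on the corresponding infinite triangulations the site percolation threshold is nevertheless $1/2$, and that the transition is sharp: below $1/2$ the cluster of the root has finite moments of all orders. The result covers triangulations in the universality class of $\gamma$-Liouville quantum gravity for every $\gamma\in(0,\sqrt2]$. We first show, by splitting pivotal vertices, that large degrees can be removed at the price of an arbitrarily small change of the parameter. We then combine a recent capacity inequality of Z.~Li for bounded-degree planar graphs with estimates on mated-CRT maps.
\end{abstract}

\section{Introduction}

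Angel \cite{Ang03} proved that site percolation on the uniform infinite planar triangulation has threshold $1/2$, the value found by Kesten \cite{Kes82} for the triangular lattice. His method was developed in \cite{AC15,Ric15}, and Budd and Curien \cite{BC19} used it to obtain the site threshold of every dilute bipartite Boltzmann half-plane. In these works one reveals the map along a percolation interface. The unexplored part is again a Boltzmann map, so the problem reduces to the drift of a random walk.

The other universality classes of two-dimensional quantum gravity are obtained by weighting a map with the partition function of a critical model. Such a weight does not factorize along an independent percolation interface, and no random walk appears. It is natural to ask whether Angel's value belongs to the exactly solvable case only. We show that it does not.

\paragraph{Decorated triangulations.} We consider three families of infinite triangulations $T$ of the plane. Each has a distinguished set of \textbf{admissible} edges, and is the local limit of a finite model rooted at a uniform admissible edge. We refer to \cite[Sections 1.4 and 3]{GHS20} for the constructions.

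\begin{enumerate}
\item \emph{Spanning trees} \cite{She16,Che17}. Take a uniform pair made of a planar map $M$ with $n$ edges and a spanning tree. Place a vertex in each face and join it to all corners of that face. These radial edges are the admissible ones. Together with the tree and the dual tree they form the triangulation of Mullin's bijection.
\item \emph{Schnyder woods} \cite{LSW24}. Take a uniform pair made of a simple triangulation $M$ with $n$ inner vertices and a Schnyder wood. Here $T=M$ and all edges are admissible.
\item \emph{Bipolar orientations} \cite{KMSW19}. Let $\nu$ be a centered, finitely supported law on
$$\{(1,-1)\}\cup\{(-i,j): i,j\ge0,\ i+j\ge1\}$$
with $\nu(-i,j)=\nu(-j,i)$ and $\nu(0,1)>0$. Take a bipolar-oriented map $M$ with $n$ edges and fixed boundary lengths, with weight $\nu(1,-1)$ per vertex and weight $\nu(-i,j)$ per inner face having $i+1$ edges on its left and $j+1$ on its right. Place a vertex in each inner face of degree at least $4$ and join it to the corners. The edges of $M$ are the admissible ones. If $\nu$ is uniform on $(1,-1),(-1,0),(0,1)$, we get the uniform bipolar-oriented triangulation.
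\end{enumerate}

We call the local limits \textbf{decorated triangulations}. Each is encoded by a two-dimensional walk with correlation $-\cos(\pi\gamma^2/4)$, where $\gamma$ is given in Table \ref{tbl:models}. In the third family every $\gamma\in(0,\sqrt2)$ occurs: it suffices to mix triangles with faces of type $(i,j)=(1,1)$, or of types $(k,0)$ and $(0,k)$, see \cite[Remark 1]{KMSW19}.

\begin{table}[h]
\centering
\begin{tabular}{l|cccc}
 & spanning trees & Schnyder woods & bipolar, triangles only & bipolar, general $\nu$\\\hline
$\gamma$ & $\sqrt2$ & $1$ & $\sqrt{4/3}$ & any value in $(0,\sqrt2)$
\end{tabular}
\caption{\label{tbl:models}Universality classes. Uniform triangulations have $\gamma=\sqrt{8/3}$.}
\end{table}

\paragraph{The percolation threshold.} Given $T$, declare the vertices open with probability $p$, independently of each other and of the decoration. We write $\PP_p$ for the joint law. Let $o,o'$ be the endpoints of the root edge, and let $\Cl$ be the open cluster containing them once both are declared open.

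\begin{theorem}[Threshold and sharpness]\label{thm:main}
For every decorated triangulation we have $p_{c,\mathrm{site}}=1/2$ almost surely. More precisely:
\begin{enumerate}
\item[(i)] if $p<1/2$, then $\EE_p[|\Cl|^k]<\infty$ for all $k\ge1$;
\item[(ii)] if $p>1/2$, there is almost surely exactly one infinite open cluster.
\end{enumerate}
\end{theorem}

The inequality $p_{c,\mathrm{site}}\ge1/2$ is not new. After a uniform lower bound of Peled \cite{Pel20}, Glazman, Harel and Zelesko \cite{GHZ25} showed that for $p\le1/2$ a planar graph has zero or infinitely many infinite clusters. For local limits of finite planar maps the second option is excluded \cite{AL07}, so there is also no percolation at $1/2$. The new statements are (i) and (ii). To our knowledge they give the first exact threshold for independent percolation on these maps.

The symmetry between the two colors does not by itself force percolation above $1/2$. Z.~Li \cite{Li26} recently proved that $p_{c,\mathrm{site}}\le1/2$ for bounded-degree triangulations of isoperimetric dimension at least $2$, and gave counterexamples of dimension arbitrarily close to $2$. Decorated triangulations satisfy neither hypothesis: their degrees are unbounded, and they contain arbitrarily large sets enclosed by three edges. We do rely on the finite inequality behind Li's theorem, recalled as Theorem \ref{thm:Li} below. For $p<1/2$ and degrees at most $D$, it bounds a crossing probability by a $q$-capacity with $q=q(p,D)>2$. An exponent larger than $2$ is what allows us to absorb the logarithmic errors in the coupling of Gwynne, Holden and Sun \cite{GHS20} between $T$ and a mated-CRT map. Since this exponent depends on $D$, we must first reduce to bounded degrees.

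\paragraph{Removing the large degrees.} Vertices of large degree are rare, but they could a priori carry all long connections. We exclude this by changing the triangulation itself. A pivotal vertex of degree $d$ can be split in about $d^2$ ways that keep it pivotal, while the inverse operation, contracting an edge, can be done in only $d$ ways. This suffices for every law that is \emph{tolerant} to splitting (Definition \ref{def:tolerant}), and decorated triangulations are tolerant. For a subgraph $H$ of $T$, let $\Cl_H$ be the union of the open clusters of $H$ that contain a $T$-neighbor of $o$ or $o'$.

\begin{theorem}[Reduction to bounded degrees]\label{thm:degree}
Let $T$ be a tolerant random triangulation, let $0<p<p'<1$ and $k\ge1$. There are constants $D,C$ and a random subgraph $H$ of $T$ with degrees at most $D$, chosen independently of the site percolation, such that
$$\PP_p(|\Cl|\ge n)\le C\,n^{-k}\,\EE_{p'}\big[|\Cl_H|^k\big]\qquad\text{for all } n\ge k+2.$$
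\end{theorem}

The proof follows the interpolation scheme of Aizenman and Grimmett \cite{AG91}, with a ghost field as in \cite{AB87}, except that the local modification acts on the lattice. Our other new ingredient is Proposition \ref{prop:fine}. It shows that every set of many cells of the mated-CRT map stretches across a disc in which all cells are comparatively small.

\section{Splitting vertices}

An infinite triangulation is here a locally finite, one-ended, rooted planar map without loops in which all faces are triangles. Multiple edges are allowed, so a cycle may have length $2$. We write $B_R$ for the subgraph induced by the vertices at distance at most $R$ from $o$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Tolerance}

A \textbf{splitting} of $T$ is a triple $\mathsf s=(v,e,f)$, where $v\notin\{o,o'\}$ is a vertex and $e,f$ are distinct admissible edges at $v$. The triangulation $T^{\mathsf s}$ is obtained as follows. Cut along $e$ and $f$, which doubles these two edges and the vertex $v$. Call $v'$ the copy of $v$ that carries the edges lying strictly between $e$ and $f$ in counterclockwise order, and keep the name $v$ for the other copy. The cut opens a quadrangle, in which we draw the diagonal $vv'$. The pair $(T,\mathsf s)$ is recovered from $T^{\mathsf s}$ and the oriented edge $\vec e_{\mathsf s}=(v\to v')$ by contracting that edge.

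\begin{definition}\label{def:tolerant}
A random infinite triangulation with admissible edges is \textbf{tolerant} if there are constants $\Delta,K_0$ such that the following hold.
\begin{enumerate}
\item At a vertex of degree larger than $\Delta$, among two consecutive edges at least one is admissible.
\item For every measurable function $G\ge0$ of a rooted triangulation with a marked oriented edge,
\begin{equation}\label{eq:tolerant}
\EE\Big[\sum_{\mathsf s}G(T^{\mathsf s},\vec e_{\mathsf s})\Big]\le K_0\,\EE\Big[\sum_{\vec e}G(T,\vec e\,)\Big],
\end{equation}
where the sums are over all splittings and all oriented edges of $T$.
\end{enumerate}
\end{definition}

\subsection{The decorated models}

\begin{proposition}\label{prop:tolerant}
Decorated triangulations are tolerant.
\end{proposition}

\begin{proof}
The first condition is immediate. In the spanning tree model each triangle has two radial edges, and in the bipolar model the added vertices have bounded degree.

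We now check that in the finite models a splitting at an inner vertex extends to the decoration, injectively and with a bounded loss of weight.

\emph{Spanning trees.} The copies of $e$ and $f$ are radial, and $vv'$ is added to the tree that contained $v$. This gives the triangulation of a tree-decorated map with one more edge.

\emph{Bipolar orientations.} Orient the copies of $e$ and $f$ like the originals. If one of $v,v'$ has no incoming edge, orient $vv'$ towards it. If one of them has no outgoing edge, orient $vv'$ away from it. Otherwise orient it from $v$ to $v'$. These rules do not conflict, because each copy carries an edge and the original vertex had edges of both kinds. No source or sink is created, and a directed cycle would contract to a closed directed walk of the original map. The old faces keep their types, and we have added one vertex and two triangles. The weight is thus multiplied by $\nu(1,-1)\nu(0,1)^2>0$.

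\emph{Schnyder woods.} The split triangulation is simple. Schnyder woods are in bijection with the orientations of the inner edges in which every inner vertex has outdegree $3$, see \cite{FO01}. Suppose that $j$ of the edges $e,f$ leave $v$. For these, let both copies leave $v$ and $v'$. For each of the other $2-j$ edges, keep the orientation of one copy and reverse the other. The outdegrees of the neighbors are then unchanged. Counting $vv'$, we have $3-j$ outgoing edges, each of which we may give to either $v$ or $v'$. The original vertex had $3-j$ other outgoing edges. If $i$ of them stay at $v$, give $3-j-i$ of the free edges to $v$ and $i$ to $v'$, by some fixed rule. Both outdegrees are then $3$. The original orientation can be recovered, since $e$ left $v$ if and only if both its copies are outgoing, and likewise for $f$.

It remains to pass to the limit. Let $Z_n$ be the total weight of the rooted decorated maps of size $n$, and let $n_0$ be the increase in size caused by a splitting. Since $Z_n$ grows at most exponentially, $Z_{n+n_0}/Z_n$ is bounded along some sequence $n\to\infty$. Let $G$ be the indicator that a ball around the root, containing the marked edge well in its interior, is a prescribed one. Both sums in \eqref{eq:tolerant} are then bounded local functions of $T$. By the injection, the expectation of the left sum at size $n$ is at most $CZ_{n+n_0}/Z_n$ times that of the right sum at size $n+n_0$, up to an error $o(1)$ from the event that the root is close to the outer face. Local convergence gives \eqref{eq:tolerant} for such $G$, with $K_0$ independent of $G$.

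Both sides of \eqref{eq:tolerant} define locally finite measures, and every open set is a countable disjoint union of such events. Outer regularity gives the general case.
\end{proof}

\section{Removing the large degrees}

In this section we prove Theorem \ref{thm:degree}. Fix $p<p'$ and $k$, and choose $b<1$ such that $p_1=p/b<p'$.

\subsection{An interpolating model}

Let $D,L\ge1$, $g\in(0,1/2]$ and $0\le s\le u\le p'$. Given $T$, retain each edge independently with probability $b$. A vertex is \emph{light} if at most $D$ retained edges are incident to it. The vertices $o,o'$ are open. Every other vertex is independently open, with probability $u$ if it is light and $s$ if it is not. Independently, each vertex other than $o,o'$ is \emph{green} with probability $g$.

A \textbf{witness} is a forest with at most $L$ vertices, made of two trees rooted at $o$ and $o'$, whose edges form $k$ paths from the roots to $k$ distinct green vertices. Its degrees are at most $k+1$. Let $\mathcal E$ be the event that some witness is \emph{open}, meaning that its vertices are open and its edges retained. Let $F_b(u,s)$ be the probability of $\mathcal E$, averaged over $T$. A vertex $v\notin\{o,o'\}$ is pivotal if changing its state changes the occurrence of $\mathcal E$. Put
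$$\pi_d=\EE\big[\#\{v\text{ pivotal}:\deg_T(v)=d\}\big].$$
Open pivotal vertices lie on every open witness, so $\sum_d\pi_d\le L/s$.

\begin{lemma}[Pivotal vertices have small degree]\label{lem:pivotal}
There are constants $d_1,K_1$, not depending on $D,L,g,u,s$, such that for $s>0$
$$\sum_{d\ge d_1}d^2\pi_d\le K_1\sum_{d<d_1}\pi_d.$$
\end{lemma}

\begin{proof}
In a given configuration, call a splitting $(v,e,f)$ \emph{harmless} if the following hold: $v$ is pivotal; at least one edge lies strictly between $e$ and $f$; and when $v$ is opened, some open witness uses none of the edges strictly between $e$ and $f$.

Let $v$ be pivotal of degree $d$. A witness uses at most $k+1$ edges at $v$, so it avoids at least $d/(k+1)-1$ consecutive ones. If $d>\Delta$, at least every other one of these is admissible. Hence there are $c_0,d_0$, depending only on $k$ and $\Delta$, such that $v$ has at least $c_0d^2$ harmless splittings when $d\ge d_0$.

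We claim that for fixed $T$ and $\mathsf s=(v,e,f)$,
\begin{equation}\label{eq:surgery}
\PP(v\text{ is pivotal in }T^{\mathsf s})\ge \tfrac12(1-b)^2(1-p')\;\PP(\mathsf s\text{ is harmless in }T).
\end{equation}
Identify the edges of $T$ with edges of $T^{\mathsf s}$, sending $e,f$ to their copies at $v$. In $T^{\mathsf s}$, require that the copies of $e,f$ at $v'$ are not retained, and that $v'$ is closed and not green. Whatever the states of the other edges and vertices, this costs at most the factor in \eqref{eq:surgery}. Every vertex other than $v,v'$ then has the same number of retained edges in $T$ and in $T^{\mathsf s}$. We may therefore couple the two models so that all common edges, all green marks of old vertices and the states of all old vertices except $v$ agree.

Suppose that $\mathsf s$ is harmless. If $v$ is closed, an open witness in $T^{\mathsf s}$ would avoid $v$ and $v'$. It would then be an open witness in $T$, and there is none. If $v$ is open, the witness in the definition of harmlessness is still present in $T^{\mathsf s}$. So $v$ is pivotal in $T^{\mathsf s}$, which proves \eqref{eq:surgery}.

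Now apply \eqref{eq:tolerant}, taking for $G(T,\vec e\,)$ the conditional probability given $T$ that the origin of $\vec e$ is pivotal and has degree at most $N$. A harmless splitting does not increase the degree of $v$. We obtain
$$\sum_{d=d_0}^Nd^2\pi_d\le K\sum_{d\le N}d\,\pi_d,\qquad\text{where } K=\frac{2K_0}{c_0(1-b)^2(1-p')}.$$
All terms are finite. Take $d_1\ge\max(d_0,2K)$. The terms with $d\ge d_1$ on the right are absorbed by half of the corresponding terms on the left. Letting $N\to\infty$ gives the lemma with $K_1=2Kd_1$.
\end{proof}

\subsection{Integrating the inequality}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
We first account for the removed edges, as in Hammersley's comparison of site and bond dilution \cite{Ham80}. When $u=s$ the model is a product measure. On $\mathcal E$, fix an open witness. Each retained pivotal edge lies on it, and the endpoint of that edge away from the root is an open pivotal vertex. Distinct edges give distinct vertices. By Russo's formula, $\beta\mapsto F_\beta(p/\beta,p/\beta)$ is therefore non-increasing on $[b,1]$, and
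$$F_1(p,p)\le F_b(p_1,p_1).$$

Next let $\kappa=(p'-p_1)/p_1$ and choose $D\ge d_1$ with $K_1/D^2\le\kappa$. Vertices of degree at most $D$ in $T$ are light. Russo's formula and Lemma \ref{lem:pivotal} give, for $s>0$,
$$\partial_sF_b\le\sum_{d>D}\pi_d\le\kappa\sum_{d\le D}\pi_d\le\kappa\,\partial_uF_b.$$
Differentiation under the expectation is justified by the bound $L/s$, which holds conditionally on $T$. Thus $s\mapsto F_b(p_1+\kappa(p_1-s),s)$ is non-increasing on $(0,p_1]$. It is continuous at $0$, because given $T$ the event $\mathcal E$ involves finitely many vertices. Altogether
$$F_1(p,p)\le F_b(p',0).$$

Let $H$ consist of the light vertices other than $o,o'$ and the retained edges between them. Its degrees are at most $D$, and $F_b(p',0)\le g^k\,\EE_{p'}[|\Cl_H|^k]$. As $L\to\infty$, the left side $F_1(p,p)$ tends to the probability that $\Cl$ contains $k$ green vertices. For $g=1/n$ with $n\ge k+2$, this is at least $c\,\PP_p(|\Cl|\ge n)$, where $c>0$ depends only on $k$.
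\end{proof}

\section{Fine discs in the mated-CRT map}

This section concerns the continuum only. Fix $\gamma\in(0,2)$ and write $\DD(x,\ell)$ for the open Euclidean disc of center $x$ and radius $\ell$.

\subsection{Cells}

We recall the setting of \cite{DMS21}, following \cite[Section 1]{GMS19}. Let $h$ be the circle-average embedding of a $\gamma$-quantum cone and $\mu$ its area measure. In the unit disc we may write $h=h^0-\gamma\log|\cdot|$, where $h^0$ is a whole-plane Gaussian free field with zero average on the unit circle. Let $\eta$ be an independent whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized so that $\eta(0)=0$ and $\mu(\eta([s,t]))=t-s$. A \emph{segment} is a set $\eta([s,t])$. Segments that correspond to disjoint open time intervals have $\mu$-null intersection.

For $\eps>0$ the \textbf{cells} are $\cell_i=\eta([(i-1)\eps,i\eps])$, $i\in\ZZ$. Join $i$ and $j$ when their cells share a non-trivial boundary arc. For every $\eps$, the resulting graph has the law of the mated-CRT map $\GG$. Consecutive integers are always adjacent.

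If an open connected set $O$ meets finitely many cells, then these cells induce a connected subgraph of $\GG$. Indeed, two non-adjacent cells meet in a totally disconnected compact set, and a finite union of such sets does not disconnect $O$.

\begin{lemma}\label{lem:standard}
There is $\alpha\in(0,1)$ such that, for every $\zeta>0$, the following hold with probability $1-O(\eps^\alpha)$ as $\eps\to0$.
\begin{enumerate}
\item[(i)] Every segment of mass at most $\eps$ that meets $\DD(0,\frac14)$ has diameter at most $\eps^\alpha$. Every subset of $\DD(0,\frac12)$ of diameter at most $\eps^{1/\alpha}$ has mass less than $\eps$.
\item[(ii)] Every segment in $\DD(0,\frac12)$ of diameter $d\in[\eps^{3/\alpha},\eps^\alpha]$ contains a disc of radius $\eps^\zeta d$.
\item[(iii)] We have $|\eta(t)|\ge\eps$ whenever $|t|>\eps^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three known facts, in which $r\to0$.
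\begin{itemize}
\item For fixed $\xi\in(0,1)$, outside an event of probability smaller than any power of $r$, for all $\delta\le r$ every segment in the unit disc of diameter at least $\delta^{1-\xi}$ contains a disc of radius $\delta$ \cite[Proposition 3.4 and Remark 3.9]{GHM20}.
\item With probability $1-O(r^c)$, all discs of radius $r$ in $\DD(0,\frac34)$ have mass between $r^C$ and $r^c$. This is the usual union bound with the moments of Gaussian multiplicative chaos \cite[Section 2]{RV14}. The singularity at $0$ is harmless since $\gamma<2/\gamma+\gamma/2$.
\item With probability $1-O(r^c)$, the disc $\DD(0,r)$ is contained in a segment of Lebesgue measure at most $r$. This is \cite[Proposition 6.2]{HS18} together with the scale invariance of SLE.
\end{itemize}
The first fact with $\xi$ small gives (ii). The first two facts, with $\xi=1/2$, give (i) if $\alpha$ is small enough.

For (iii), let $\eta([s,t])\supset\DD(0,\eps)$ have Lebesgue measure at most $\eps$. It stays in $\DD(0,\eps^{1/4})$, since otherwise it would contain a disc of radius $\eps^{1/2}$. Hence $t-s\le\eps^{c/4}$. The curve cannot visit $\DD(0,\eps)$ at a time outside $[s,t]$, as a short segment around that time would have positive mass and lie in $\eta([s,t])$. In particular $0\in[s,t]$, and (iii) follows.
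\end{proof}

\subsection{Sets of many cells}

\begin{definition}
Let $q\in(2,\infty]$ and $\delta>0$. The disc $\DD(x,\ell)$ is \textbf{$(q,\delta)$-fine} if the cells meeting $\DD(x,10\ell)$ all have index $|i|\le1/\eps$, and the $\ell^q$-norm of their diameters is at most $\delta\ell$.
\end{definition}

The sizes of the cells vary by powers of $\eps$, so a set of many cells may be much smaller than a single cell nearby. The next proposition finds a scale at which such a set is large and all surrounding cells are small. The reason is that several separated places of large mass are very unlikely unless the field is high on average around them.

\begin{proposition}\label{prop:fine}
Let $2<q<\infty$ and $\theta\in(0,1)$. There are $a,c\in(0,1)$ and, for each small $\eps$, a deterministic family of at most $\eps^{-2/\alpha}$ discs such that the following holds with probability $1-O(\eps^{\alpha^2/2})$. For every Borel set $Y\subset\DD(0,\eps^{\alpha/2})$ with $\mu(Y)\ge\eps^{1-\theta}$, the family contains a $(q,\eps^c)$-fine disc $\DD(x,\ell)$ such that $Y\cap\DD(x,\ell/4)$ has two points at distance at least $a\ell$.
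\end{proposition}

\begin{proof}
Choose an integer $m\ge2$ with $m\theta/4\ge2/\alpha+1$, put $m'=4m+4$, and choose an even integer $N$ with $\log(2m')\le\frac14\alpha\theta\log N$. Cut the square $[-\eps^{\alpha/2},\eps^{\alpha/2}]^2$ into $N^2$ equal closed squares, its children. Repeat until the side is at most $\frac12\eps^{1/\alpha}$. This takes at most $1+\log(1/\eps)/(\alpha\log N)$ generations, and at most $\eps^{-2/\alpha}$ squares have children. With each such square $Q$, of center $x$ and side $s$, associate the disc $\DD(x,4s)$. These discs form our family.

We work on the event of Lemma \ref{lem:standard}, with $\zeta$ to be chosen at the end. By part (iii) of that lemma, applied with $100\eps^{\alpha/2}$ in place of $\eps$, we may also assume that all cells meeting $\DD(0,100\eps^{\alpha/2})$ have index $|i|\le1/\eps$.

\medskip\noindent\emph{A square with many heavy children.} Call a square $Q$ heavy if $\mu(Y\cap Q)\ge\eps^{1-\theta/2}$. Suppose that every square has fewer than $m'$ heavy children. If $\mu(Y\cap Q)\ge2N^2\eps^{1-\theta/2}$, the heavy children of $Q$ carry at least half of this mass, so one of them carries a fraction at least $1/(2m')$. Descend in this way from the initial square. By the choice of $N$, the mass stays above $\eps^{1-3\theta/4}/(2m')$, so for small $\eps$ the descent reaches the last generation. This contradicts Lemma \ref{lem:standard}(i).

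Hence some square $Q$ has $m'$ heavy children. At most four of them contain the origin. Sorting the others by the parity of their coordinates, we find $m$ heavy children that are pairwise disjoint and avoid the origin. In particular $Y\cap Q$ has two points at distance at least $s/N$. We take $a=1/(4N)$, and it remains to show that $\DD(x,4s)$ is fine.

\medskip\noindent\emph{Masses near $Q$.} For any square $Q$ with children, let $h^0_s(x)$ be the average of $h^0$ on the circle of center $x$ and radius $s$. The field $h^0(x+s\,\cdot)-h^0_s(x)$ has the law of $h^0$. Let $\mu_Q$ be its area measure, and put
$$w_Q=s^{2+\gamma^2/2}\,e^{\gamma h^0_s(x)}\max(|x|,s)^{-\gamma^2}.$$
On $\DD(x,50s)$ we have $|z|\le51\max(|x|,s)$. Since $N$ is even, the origin is a vertex of the grid of children, so $|z|\ge\max(|x|,s)/(2N)$ on a child that avoids the origin. Consequently
\begin{equation}\label{eq:compare}
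\mu(x+sE)\ge c\,w_Q\,\mu_Q(E)\ \text{ if } E\subset\DD(0,50),\qquad \mu(x+sE)\le C\,w_Q\,\mu_Q(E)\ \text{ if } x+sE\text{ is such a child.}
\end{equation}

If $x+sE_1,\dots,x+sE_m$ are disjoint children, the covariance of the field between different $E_i$ is bounded, so $\EE[\prod_i\mu_Q(E_i)]\le C$. By Markov's inequality and the choice of $m$, with probability $1-O(\eps)$,
\begin{equation}\label{eq:upper}
\min_i\mu_Q(E_i)\le\eps^{-\theta/4}\quad\text{for all $Q$ and all choices of $m$ disjoint children.}
\end{equation}
For each $j\ge1$, the $\mu_Q$-mass of a disc of radius $r\le 1$ in $\DD(0,50)$ has moment of order $-j$ at most $C_jr^{-C_j}$, see \cite[Section 2]{RV14}. Take $j$ large and then $c_1\in(0,1)$ small. A union bound over the squares and over a grid of discs shows that, with probability $1-O(\eps)$,
\begin{equation}\label{eq:lower}
\mu_Q(E)\ge\eps^{\theta/8}\quad\text{for all $Q$ and all discs $E\subset\DD(0,50)$ of radius }\eps^{c_1}.
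\end{equation}
For the square found above, \eqref{eq:compare} and \eqref{eq:upper} give $w_Q\ge c\,\eps^{1-\theta/4}$. By \eqref{eq:compare} and \eqref{eq:lower}, every disc of radius $\eps^{c_1}s$ in $\DD(x,50s)$ then has mass larger than $\eps$.

\medskip\noindent\emph{Diameters near $Q$.} Take $\zeta=(q-2)c_1/(2q)$ and $d=\eps^{c_1-\zeta}s$. Suppose a cell meeting $\DD(x,40s)$ has diameter larger than $d$. Then $\eps^{3/\alpha}\le d\le\eps^\alpha$, and the cell contains a segment of diameter $d$ in $\DD(x,50s)$. By Lemma \ref{lem:standard}(ii) it contains a disc of radius $\eps^{c_1}s$, which is too heavy. So all these cells have diameter at most $d$.

By Lemma \ref{lem:standard}(i) and (ii), each of them contains a disc of radius $\eps^\zeta\diam(\cell_i)$. These discs are disjoint and lie in $\DD(x,50s)$, so $\sum\diam(\cell_i)^2\le2500\,s^2\eps^{-2\zeta}$. Therefore
$$\sum\diam(\cell_i)^q\le2500\,s^q\,\eps^{(q-2)c_1-q\zeta}=2500\,s^q\,\eps^{(q-2)c_1/2},$$
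and $\DD(x,4s)$ is $(q,\eps^c)$-fine for some $c>0$.
\end{proof}

\section{Application to percolation}

From now on $T$ is a decorated triangulation and $\gamma$ is the corresponding parameter.

\subsection{Drawing $T$ in the plane}

We need the following form of the coupling of Gwynne, Holden and Sun.

\begin{proposition}[\cite{GHS20}]\label{prop:GHS}
There are maps $\phi:V(T)\to\ZZ$ and $\psi:\ZZ\to V(T)$, with $\phi(o)=0$ and $\psi(0)=o$, that have the following property. For every $\beta>0$ there is $K$ such that, for each large $R$, one can couple $T$ and $\GG$ so that with probability $1-O(R^{-\beta})$, writing $\Lambda=(\log R)^K$:
\begin{enumerate}
\item[(a)] $B_R$ has at most $R^K$ edges, and $|\phi|\le R^K$ on $B_R$;
\item[(b)] to each pair of adjacent vertices $u,v\in B_R$ one can assign a path of $\GG$ from $\phi(u)$ to $\phi(v)$ with at most $\Lambda$ vertices, so that each vertex of $\GG$ lies on at most $\Lambda$ of these paths;
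\item[(c)] $d_T(\psi(i),\psi(j))\le\Lambda$ whenever $i,j\in[-R,R]$ are adjacent in $\GG$;
\item[(d)] $d_T(v,\psi(\phi(v)))\le\Lambda$ for $v\in B_R$, and $d_\GG(i,\phi(\psi(i)))\le\Lambda$ for $|i|\le R$.
\end{enumerate}
\end{proposition}

For the underlying map $M$ this is \cite[Theorem 1.9, Lemma 1.11 and Remark 1.2]{GHS20}, applied on a time window of length a large power of $R$. When $T\ne M$, the additional vertices of $T$ are faces of $M$, and we extend $\phi$ to a face by its value at an incident vertex. The degrees of the vertices and faces next to the edge visited at a given time of the encoding walk have exponential tails. They are thus at most $(\log R)^2$ throughout any polynomial window, outside an event of probability smaller than any power of $R$. An edge of $T$ can then be replaced by a path of $M$ along at most two faces, and an edge of $M$ by at most two edges of $T$. This only changes $K$.

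Realize $\GG$ as the graph of cells of mass $\eps$, where $\Lambda(1+1/\eps)\le R$, and put
$$z(v)=\eta(\eps\phi(v))\in\cell_{\phi(v)},\qquad v\in B_R.$$
This drawing need not be planar. The next lemma gives the topological information that we shall need.

\begin{lemma}[Lifting connected sets]\label{lem:lift}
Assume (b)--(d), and let $\DD(x,\ell)$ be $(q,\delta)$-fine with $3\Lambda^2\delta\le1$.
\begin{enumerate}
\item[(i)] The lengths $|z(u)-z(v)|$, over the adjacent pairs $\{u,v\}$ of $B_R$ with $z(u)\in\DD(x,5\ell)$, have $\ell^q$-norm at most $\Lambda\delta\ell$.
\item[(ii)] With each non-empty connected $X\subset\DD(x,4\ell)$ one can associate a non-empty connected set of vertices $\hat X\subset B_R$, increasing in $X$, such that $z^{-1}(X)\subset\hat X$ and every point of $z(\hat X)$ is within distance $3\Lambda^2\delta\ell$ of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cells of the path assigned to $\{u,v\}$ in (b) all meet $\DD(x,10\ell)$, and the sum of their diameters bounds $|z(u)-z(v)|$. H\"older's inequality and the two bounds in (b) give (i).

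For (ii), let $I$ be the set of indices of the cells meeting the open $\delta\ell$-neighborhood of $X$. It is connected in $\GG$. Let $\hat X$ be the set of vertices within distance $\Lambda$ of $\psi(I)$. By (c), it is connected and lies within distance $\Lambda(1+1/\eps)$ of $o$. By (d), it contains $z^{-1}(X)$. If $d_T(v,\psi(i))\le\Lambda$ with $i\in I$, then $d_\GG(\phi(v),i)\le\Lambda^2+\Lambda$ by (b) and (d). So $z(v)$ is within distance $(\Lambda^2+\Lambda+2)\delta\ell\le3\Lambda^2\delta\ell$ of $X$.
\end{proof}

\subsection{The subcritical phase}

\begin{theorem}[{Li \cite[Theorem E]{Li26}}]\label{thm:Li}
For every $D$ there is $c_D>0$ with the following property. Let $\mathcal N$ be a finite simple plane graph with two vertices $\mathsf x\ne\mathsf y$ on a common face, all other vertices having degree at most $D$. Declare $\mathsf x,\mathsf y$ open, and open the other vertices independently with probability $p\in(0,1/2)$. Then, with $q=2+c_D(1/2-p)$,
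$$\PP(\mathsf x\leftrightarrow\mathsf y)\le60\sum_{uv\in E(\mathcal N)}|f(u)-f(v)|^q$$
for every $f:V(\mathcal N)\to[0,1]$ with $f(\mathsf x)=0$ and $f(\mathsf y)=1$.
\end{theorem}

Fix $p'<1/2$ and $D$, and let $q=2+c_D(1/2-p')$. Let $H$ be a subgraph of $T$ with degrees at most $D$, and perform site percolation on $H$ with parameter $p'$. Given a disc and an open horizontal or vertical strip $\Sigma$, we say that $\Sigma$ is \emph{crossed} in the disc if some open path of $H\cap B_R$ has its image under $z$ in the disc and meets both components of $\mathbb C\setminus\Sigma$.

\begin{lemma}[Crossing a strip]\label{lem:strip}
Assume (b)--(d). Let $\DD(x,\ell)$ be $(q,\delta)$-fine, and let $\Sigma$ have width $\tau\ell$ with $12\Lambda^2\delta\le\tau\le1$. Given $T$, $H$ and $z$, the event that $\Sigma$ is crossed in $\DD(x,\ell)$ is contained in an event that depends only on the vertices of $z^{-1}(\Sigma)$ and has probability at most $60(2\Lambda\delta/\tau)^q$.
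\end{lemma}

\begin{proof}
We may assume that $x=0$, $\ell=1$ and $\Sigma=\{t<\mathrm{Re}\,z<t+\tau\}$ with $[t,t+\tau]\subset[-1,1]$. Consider
$$X=[-2,t]\times[-2,2],\qquad Y=[t+\tau,2]\times[-2,2],\qquad Z=[-2,2]\times\{2\}.$$
By Lemma \ref{lem:lift}, the images of $\hat X,\hat Y,\hat Z$ lie within $\tau/4$ of $X,Y,Z$. In particular $\hat X$ and $\hat Y$ are disjoint and not adjacent. Let $W$ be the set of vertices $v\in B_R\setminus(\hat X\cup\hat Y)$ with $|z(v)|<1$, so that $z(W)\subset\Sigma$.

Keep the edges of $H$ that join $W$ to $W\cup\hat X\cup\hat Y$, identify $\hat X$ to a vertex $\mathsf x$ and $\hat Y$ to a vertex $\mathsf y$, and merge parallel edges. Since $\hat X$ and $\hat Y$ are connected in $T$, the resulting graph $\mathcal N$ is a minor of $T$. The connected set $\hat Z$ meets both $\hat X$ and $\hat Y$ and avoids $W$, so $\mathcal N$ with an extra edge $\mathsf{xy}$ is still a minor of $T$. Hence $\mathcal N$ has a plane embedding with $\mathsf x,\mathsf y$ on a common face.

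If $\Sigma$ is crossed, then $\mathsf x\leftrightarrow\mathsf y$ in $\mathcal N$, an event that depends only on $W$. Let $\chi$ be the $(2/\tau)$-Lipschitz function equal to $0$ on $(-\infty,t+\tau/4]$ and to $1$ on $[t+3\tau/4,\infty)$. Then $f=\chi(\mathrm{Re}\,z)$ vanishes on $\hat X$ and equals $1$ on $\hat Y$. Theorem \ref{thm:Li} and Lemma \ref{lem:lift}(i) give the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $p<p'<1/2$. By Proposition \ref{prop:tolerant} and Theorem \ref{thm:degree}, it suffices to show that $|\Cl_H|$ has finite moments of all orders under $\PP_{p'}$, whenever $H$ has degrees at most $D$ and is chosen independently of the sites.

Fix $\beta\ge10$ and let $n$ be large. Put $\eps=n^{-2\beta/\alpha^2}$, $R=\lceil\eps^{-2}\rceil$ and $\theta=\alpha^2/(4\beta)$, so that $\eps^{-\theta}=\sqrt n$. The conclusions of Lemma \ref{lem:standard} and of Propositions \ref{prop:fine} and \ref{prop:GHS} hold with probability $1-O(n^{-\beta})$. Condition on everything except the sites, and assume that they hold. Write $\delta=\eps^c$, with $a,c$ as in Proposition \ref{prop:fine}. By (b), the map $\phi$ is at most $2\Lambda$-to-one on $B_R$, and each of $o,o'$ has at most $\Lambda$ distinct neighbors.

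Suppose that $|\Cl_H|\ge2\Lambda n$. Then $B_{n+1}$ contains an open set $S$ of $n$ vertices that is connected in $H$. Let $Y=\bigcup_{v\in S}\cell_{\phi(v)}$. Its mass is at least $\eps n/(2\Lambda)\ge\eps^{1-\theta}$. Its cells are within distance $n^2$ of $0$ in $\GG$, so $Y\subset\DD(0,\eps^{\alpha/2})$ by Lemma \ref{lem:standard}(i). Proposition \ref{prop:fine} provides a $(q,\delta)$-fine disc $\DD(x,\ell)$ of the family. Since the cells there have diameter at most $\delta\ell$, there are $u,v\in S$ with images in $\DD(x,\ell/3)$ and $|z(u)-z(v)|\ge a\ell/2$.

Follow a path of $S$ from $u$ to $v$, and stop as soon as its image is at distance at least $a\ell/2$ from $z(u)$. Its steps have length at most $\Lambda\delta\ell$, so the image stays in $\DD(x,\ell)$. One of its two coordinates varies by at least $a\ell/3$. Fix an integer $J$ and put $\tau=a/(3J+3)$. Then $J$ consecutive strips of the grid of mesh $\tau\ell$ based at $x$ are crossed in $\DD(x,\ell)$.

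The events given by Lemma \ref{lem:strip} for disjoint strips are independent. Summing over the fine discs of the family and over the positions of the strips, the conditional probability that $|\Cl_H|\ge2\Lambda n$ is at most
$$\eps^{-2/\alpha}\cdot\frac C\tau\cdot\Big(60\,\big(2\Lambda\eps^c/\tau\big)^q\Big)^J.$$
Since $\Lambda=O((\log n)^K)$, this is $O(n^{-\beta})$ if $J$ is large enough. Hence $\PP_{p'}(|\Cl_H|\ge n^2)=O(n^{-\beta})$ for every $\beta$.
\end{proof}

\subsection{The supercritical phase}

For $p>1/2$, part (i) applies to the closed vertices. To conclude that they do not surround the root, we need to know that distant cycles around the root are long. For a cycle $\Gamma$ with $o$ in its interior, let $U(\Gamma)$ be the finite set of vertices on or inside $\Gamma$, and let $r(\Gamma)=\max_{v\in U(\Gamma)}d_T(o,v)$.

\begin{lemma}\label{lem:cycles}
Almost surely, all but finitely many cycles $\Gamma$ with $o$ in their interior have length at least $r(\Gamma)^{\alpha/6}$.
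\end{lemma}

\begin{proof}
Let $r$ be a large power of $2$. By the Borel--Cantelli lemma, it suffices to show that with probability $1-O(r^{-c})$ every such cycle with $r(\Gamma)\in(r/2,r]$ has length at least $r^{\alpha/6}$.

Apply Proposition \ref{prop:GHS} with $\beta=1$. By (a) at radius $r$, we may assume that $|\phi|\le r^K$ on $B_r$. Use the coupling at radius $R=r^{2K+1}$, and assume (b)--(d). Given $\Gamma$, let $m$ be the power of $2$ with $\max_{U(\Gamma)}|\phi|\in(m/2,m]$. By (c) and (d) we have $r/2\le\Lambda(m+1)$, so $\sqrt r\le m\le2r^K$. There are $O(\log r)$ such values of $m$, and we treat them one at a time.

Define $\eps$ and $t$ by $m\eps=\eps^{\alpha^2/2}=t$, so that $m\le1/\eps\le m^2$. Put $\ell=t^\alpha$ and $\sigma=(t/2)^{1/\alpha}$, which is of order $\eps^{\alpha/2}$. Apply Lemma \ref{lem:standard} with each of $t$, $\sigma$, $10\ell$ and $\eps$ as the small parameter. With probability $1-O(m^{-c})$ we get that $|\eta|\le\ell$ on $[-t,t]$, that $|\eta|\ge\sigma$ outside $[-t/2,t/2]$, and that $\DD(0,\ell)$ is $(\infty,\eps^\alpha/\ell)$-fine. For a cycle with this value of $m$, it follows that $|z|\le\ell$ on $U(\Gamma)$ and that $|z(w)|\ge\sigma$ for some $w\in U(\Gamma)$.

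Let $X_1$ and $X_2$ be the line segments that start at $0$ and at $z(w)$, in the directions $-z(w)$ and $z(w)$ respectively, and end on the circle of center $0$ and radius $2\ell$. The connected set $\hat X_1$ contains $o$. It also contains a vertex whose image is close to the far end of $X_1$, and this vertex is not in $U(\Gamma)$. So $\hat X_1$ meets $\Gamma$. In the same way $\hat X_2$ contains $w$ and meets $\Gamma$.

The two segments are at distance at least $\sigma$. Hence two vertices of $\Gamma$ have images at distance at least $\sigma-6\Lambda^2\eps^\alpha\ge\sigma/2$. By Lemma \ref{lem:lift}(i), the length of $\Gamma$ is at least
$$\frac{\sigma}{2\Lambda\eps^\alpha}\ge\eps^{-\alpha/3}\ge r^{\alpha/6}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $p>1/2$. Call an admissible edge \emph{$n$-bad} if, once its endpoints are declared closed, they lie in a closed cluster with at least $n$ vertices. Every vertex is within distance $1$ of an admissible edge. So if a closed cluster with at least $n$ vertices meets $B_r$, there is an $n$-bad edge within distance $r+1$ of the root edge.

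As a local limit of uniformly rooted finite maps, $T$ satisfies the mass transport principle on admissible edges \cite{AL07}. Let each $n$-bad edge send unit mass to every admissible edge within distance $r+1$, provided that there are at most $(3r)^K$ of them. Together with Proposition \ref{prop:GHS}(a), this gives
$$\PP_p(\text{a closed cluster with at least $n$ vertices meets }B_r)\le O(1/r)+(3r)^K\,\PP_{1-p}(|\Cl|\ge n).$$
Take $n=(r/2)^{\alpha/6}$. By part (i), the right side is summable over $r\in\{2^j:j\ge1\}$. With Lemma \ref{lem:cycles}, we conclude that almost surely only finitely many closed cycles have $o$ in their interior.

In a triangulation of the plane, the outer neighbors of a finite connected set contain a cycle surrounding that set. Let $S$ be the union of a ball containing all the above closed cycles and of the open clusters that meet or touch this ball. If $S$ were finite, its outer neighbors would be closed and would contain a further closed cycle around $o$. So there is an infinite open cluster.

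Finally, all closed clusters are finite by part (i). The same argument with the colors exchanged shows that every ball is surrounded by an open cycle. Any two infinite open clusters meet a common such cycle, so they coincide.
\end{proof}

\begin{question}
Our proof does not cover triangulations decorated by a critical Ising or Fortuin--Kasteleyn model, for which we know no analog of Proposition \ref{prop:GHS}. It also says nothing about the exact bond threshold. Is $p_{c,\mathrm{site}}=1/2$ for those triangulations, and is $p_{c,\mathrm{bond}}=1/2$ on the self-dual spanning-tree-weighted map?
\end{question}

\end{document}
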